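\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\Sc}{\mathcal S}\newcommand{\Ec}{\mathcal E}\newcommand{\Kc}{\mathcal K}
\newcommand{\Uc}{\mathcal U}\newcommand{\OO}{\mathcal O}\newcommand{\fl}{\mathfrak l}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\sn}{sn}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GO}{O}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Den}{Den}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\GSpin}{GSpin}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}\newtheorem{rem}[thm]{Remark}
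\numberwithin{equation}{section}

\title{SIEGEL--WEIL FORMULAS FOR AUTOMORPHIC CHARACTERS\\ AND THE LIFTING OF CM FORMS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\chi$ be the quadratic character of a CM extension $E/F$. We construct a family of Fourier series of degree $n$, indexed by the characters $\mu$ of the norm one torus of $E$. It does for the spinor character $\chi\circ\sn$ of $\GO(n+1)$ what the Siegel Eisenstein series does for the trivial character. Its coefficients are explicit Euler products. For $\mu^2\ne1$ its members are Hilbert--Siegel cusp forms. They give a lifting of Ikeda type for CM forms of arbitrary level, in the parity that Ikeda's lifting omits.

At quadratic $\mu$ the family gives the theta integrals of spinor characters. Its $p$-adic derivative gives the degrees of special cycles on GSpin Shimura varieties, twisted by the character $\chi$ of the set of components. This is an arithmetic Siegel--Weil formula for automorphic characters.
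\end{abstract}

\section{Introduction}

The Siegel--Weil formula places the theta integral of the trivial character of $\GO(V)$ in a family with Eulerian Fourier coefficients, the Siegel Eisenstein series. The family matters as much as the special value. For $\dim V=n+1$ and degree $n$, its derivative computes intersection numbers on Shimura varieties \cite{Ku2,LZ}.

Snitz \cite{Sn} asked where the other automorphic characters go. He answered this for $\GO(3)$, by matching their lifts with lifts from $\GO(1)$. Gan \cite{G} found a cubic analogue, and Erez \cite{Er} studied such matchings in higher rank. These results compare one theta lift with another. They do not provide a family that could replace the Eisenstein series, or a derivative.

We construct such a family when $\dim V=n+1$, for every $n$ and for the spinor characters attached to CM extensions.

\subsection{Description of the result}

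Let $F$ be totally real and let $E=F(\sqrt d)$ be totally imaginary, with norm $N$, norm one torus $E^1$ and character $\chi=(\cdot,d)$. Fix $n\ge1$ and a totally positive $c\in F$. Let $\mu$ be a character of $E^1(F)\backslash E^1(\A)$. At each real place we embed $E$ in $\mathbb C$ so that $\mu_v(u)=u^{k_v}$ with $k_v\ge0$. Put $G=\mathrm{Mp}_{2n}$ and
\[
Y=\{(T,z)\in\Sym_n\times E:\ \det T=cNz\neq0\}.
\]

Our Fourier coefficients are products of local functions on $Y$, each defined only up to sign. The signs are fixed by Galois cochain data $o$ attached to $T$, which we call an \emph{orientation} (\S\ref{or}). Changing $o$ to $o'$ multiplies the local factors by signs $\langle o',o\rangle_v$ whose product is $1$. At split and real places there is a canonical choice $o_\can$.

For each finite $v$ we construct a smooth unitarizable representation $\Pi_v$ of $G(F_v)$ on a space of functions $f_v(o,z)$. For almost all $v$ it has a spherical vector $f^0_v$, which up to the sign is
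\[
\mu_v(z_1)\Den\bigl(T,\mu_v(\varpi)^{-1}\bigr)\quad(v\text{ split}),\qquad
\sum_{h\Lambda\supset x}\chi_v(\sn h)\quad(v\text{ inert}).
\]
In the first formula $z=(z_1,z_2)$ and $\Den$ is the normalized Siegel series. In the second, $\Lambda$ is a self-dual lattice of rank $n+1$, $x$ is an $n$-tuple of vectors with Gram matrix $T$, and the sum is over the self-dual lattices $h\Lambda$, $h\in\SO(\Lambda\otimes F_v)$, that contain $x$. For $f\in\Pi(\mu)=\otimes'_v\Pi_v$ put
\[
\Ec(f)=\sum_{\substack{T\gg0\\ \det T\in cN(E^\times)}}a_f(T)\,q^T,\qquad
a_f(T)=f(o,z)\prod_{v\mid\infty}\langle o,o_\can\rangle_v\,z_v^{k_v},
\]
where $q^T=\prod_{v\mid\infty}e^{2\pi i\tr TZ_v}$. The number $a_f(T)$ does not depend on the choice of $o$ and $z$ over $F$.

\begin{main}
Suppose $\mu^2\neq1$. For every $f\in\Pi(\mu)$ the series $\Ec(f)$ is a Hilbert--Siegel cusp form of degree $n$ and weight $(k_v+\frac{n+1}2)_v$. The map $\Ec$ is $G(\A_f)$-equivariant, and for every $T$ in the sum there is an $f$ with $a_f(T)\ne0$. At the places where $f_v=f_v^0$, the form $\Ec(f)$ is a Hecke eigenform with the Satake parameter of
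\[
(\pi_\mu\boxtimes S_n)\boxplus\chi\quad(n\text{ odd}),\qquad \pi_\mu\boxtimes S_n\quad(n\text{ even}).
\]
Here $S_n$ is the $n$-dimensional representation of Arthur's $\SL_2$, and $\pi_\mu$ is the dihedral representation induced from $y\mapsto\mu(y/\bar y)$, twisted by the discriminant character of $V_0=\langle1\rangle^{n-1}\perp(E,N)$.
\end{main}

\begin{rem}
For $n=1$ these are Hecke's theta series. The liftings of Ikeda \cite{I} and Ikeda--Yamana \cite{IY} start from $\mathrm{PGL}_2$. They give integral weight in even degree and half-integral weight in odd degree, so the Main Theorem concerns the other two cases. Representations with these parameters occur abstractly in the classifications of \cite{A,GI,Li}. Those give no Fourier expansion, and we do not use them.
\end{rem}

For $a\in F^\times$ let $\eta_a$ be the character $y/\bar y\mapsto(a,Ny)$ of $E^1$. At these quadratic characters we obtain a Siegel--Weil formula.

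\begin{thm}\label{SW}
Let $V$ be totally positive definite, of dimension $n+1$ and determinant $D$. Let $\xi_c$ be the automorphic character of $\GO(V)$ whose local components take the reflection in $y$ to $\chi_v(cD\,Q(y))$. There are an equivariant map $\Sc(V(\A_f)^n)\to\Pi(\eta_{-D})$, $\varphi\mapsto f_\varphi$, given by orbital integrals, and a constant $C\neq0$, such that the nonsingular part of
\[
\int_{\GO(V)(F)\backslash\GO(V)(\A)}\theta(Z,h,\varphi)\,\xi_c(h)\,dh
\]
is $C\,\Ec(f_\varphi)$. An automorphic character that extends $\chi\circ\sn$ from $\SO(V)$, and is not one of the $\xi_c$, has a lift with zero nonsingular part.
\end{thm}

Now let $F=\Q$ and $n\geq2$, and let $V$ have signature $(n-1,2)$ and determinant $D$. Let $\Uc=\prod\Uc_q\subset\GSpin(V)(\A_f)$ be a sufficiently small level on which $\chi\circ\sn$ is trivial. The set of components of the Shimura variety then gives a morphism $\mathrm{Sh}_\Uc\to\mathrm{Spec}\,E$. Let $\varphi=\varphi_1\otimes\dots\otimes\varphi_n\in\Sc(V(\A_f)^n)$ be factorizable, integer valued and $\Uc$-invariant.

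We assume that each prime $\ell$ split in $E$ is odd, and that $\Uc_\ell=\GSpin(\Lambda_\ell)$ and $\varphi_\ell=1_{\Lambda_\ell^n}$ for a self-dual lattice $\Lambda_\ell$. Nothing more is assumed at the other primes. For $T>0$ and a prime $\fl\mid\ell$ of $E$, consider the derived intersection number of the $n$ special divisors along $\mathcal Z(T,\varphi)$ on the smooth integral model \cite{LZ}. Let $\Int_\fl(T,\varphi)$ be its part over $\fl$, without the factor $\log\ell$.

The Eisenstein series sees only $\Int_\fl+\Int_{\bar\fl}$. To record the differences, fix a split prime $p$ and an embedding $E\subset\Q_p$. Let $h_E$ be the class number, write $\fl^{h_E}=(y_\fl)$, and put
\[
\log^-\fl=h_E^{-1}\log_p(y_\fl/\bar y_\fl),\qquad
\deg_\chi(T,\varphi)=\sum_{\fl\nmid p}\Int_\fl(T,\varphi)\log^-\fl .
\]
Since $\log^-$ vanishes at nonsplit primes, only split primes enter the sum.

\begin{thm}\label{ASW}
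Let $k=|\OO_E^\times|\,h_E(p-1)p^j$, and let $\Ec_k=\sum a_k(T)q^T$ be the cusp form of weight $k+\frac{n+1}2$ attached to $\varphi$ in \S\ref{der}. Its coefficients lie in $E$. There is a constant $C\in\Q^\times$ such that
\[
\sum_T\deg_\chi(T,\varphi)\,q^T=C\lim_{j\to\infty}\frac1k\sum_Ta_k(T)\,q^T .
\]
Both sums are over all $T>0$ with $\det T\in cN(E^\times)\cap\Z_{(p)}^\times$, and the $p$-adic limit is uniform in $T$. In particular the left side is a $p$-adic Siegel modular form in Serre's sense.
\end{thm}

The Main Theorem is proved by fixing the upper left $(n-1)\times(n-1)$ block of $T$. This cuts $Y$ into open subsets of quadratic spaces, on each of which we apply Poisson summation (\S3). The local problem is to construct a representation of $G$ in which the last $\SL_2$ acts on each of these fibres by the Weil representation. At nonsplit places this comes from a matching of orbital integrals (\S4), and at split places from the degenerate principal series (\S\ref{split}). For general ramified $\mu_v$ one braid relation remains, and we prove it globally (\S\ref{ram}). Theorem \ref{ASW} also needs a reciprocity law, which shows that a certain sign is the same in all characteristics (Lemma \ref{recip}).

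\subsection{Acknowledgments}

Several ideas are taken from earlier work. Proving modularity through Fourier--Jacobi coefficients is Ikeda's method \cite{I,IY}. The matching in \S4 is in the spirit of \cite{Sn}. Twisting a principal series by a quadratic extension is suggested by Kazhdan \cite{Kz}, and the reduction to a braid relation goes back to Kazhdan--Savin \cite{KS}. Orientations are an instance of Kim's arithmetic Chern--Simons construction \cite{Ki}, and the cocycle \eqref{massey} is a triple Massey product. The local intersection numbers in Theorem \ref{ASW} were computed by Li--Zhang \cite{LZ}. In degree one, logarithms of $\ell$-units occur as Fourier coefficients in \cite{Eh,DLR}. A cyclotomic $p$-adic theory for unitary groups is developed in \cite{DL}.

\section{Notation}

\subsection{Fields and characters}

We fix $E\subset\bar F$ and embeddings $\bar F\to\bar F_v$. At a split place the embedding gives the first projection $z\mapsto z_1$, which identifies $E^1$ with $F_v^\times$. We take $\psi=\psi_\Q\circ\Tr$, with $\psi_{\Q,\infty}(x)=e^{2\pi ix}$. In local statements we drop $v$. We write $T[a]={}^taTa$.

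Cochains are continuous cochains of the absolute Galois group with values in $\Z/2$. We write $\partial$ for the coboundary, $\cup$ for the cup product and a dot for the pointwise product. The Kummer cocycle $(a)$ is defined by $\sigma\sqrt a=(-1)^{(a)(\sigma)}\sqrt a$. For a quadratic \'etale algebra $K=F[\sqrt a]$, the symbol $\chi_K$ denotes both $(a)$ and $(\cdot,a)$.

Given $\xi\in K^\times$, choose square roots $r_0,r_1$ of its two images in $\bar F$, and define $b_\xi$ by $\sigma r_0=(-1)^{b_\xi(\sigma)}r_{\chi_K(\sigma)}$. Then
\begin{equation}\label{db}
\partial b_\xi=(N\xi)\cup\chi_K .
\end{equation}
The cochain $b_\xi$ is additive under multiplication of the roots, and changing the sign of one root adds $\chi_K$. For $t\in F^\times$ we may take $r_0=r_1$, and then $b_t=(t)$. For $u=y/\bar y$ we may take $r_0=y/\sqrt{Ny}$ and $r_1=r_0^{-1}$, and then $b_u=(Ny)$.

\subsection{The metaplectic group}

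Let $P$ be the Siegel parabolic subgroup of $G$. It is generated by $n(B)$, $B\in\Sym_n$, and lifts $m(a)$ of $a\in\GL_n$. For $V$ of dimension $n+1$, the Weil representation on $\Sc(V^n)$ satisfies
\[
\omega(n(B))\varphi(x)=\psi(\tr BQ(x))\varphi(x),\qquad
\omega(m(a))\varphi(x)=\nu_V(a)|\det a|^{\frac{n+1}2}\varphi(xa).
\]
Here $Q(x)$ is the Gram matrix and $\nu_V$ is a unitary character of the Levi subgroup. With $\nu=\nu_{V_0}$ we have
\begin{equation}\label{nu}
\nu_V(a)=\nu(a)\,(\det a,-d\det V).
\end{equation}
Satake parameters are normalized so that $\nu_V$ corresponds to the discriminant character of $V$. Let $G_1\subset G$ cover the $\SL_2$ of the last coordinate, and let $w\in G_1$ be its Weyl element. For $x\in F^{n-1}$ put $a_x=\left(\begin{smallmatrix}1_{n-1}&x\\0&1\end{smallmatrix}\right)$.

\subsection{Orientations}\label{or}

Let $\mathrm{Pin}_n\to\GO_n$ be the double cover inside the Clifford algebra with anticommuting generators $e_i$, $e_i^2=1$. A unit vector maps to the reflection in that vector. Let $T$ be a nonsingular symmetric matrix over $F$ or $F_v$. Throughout, such matrices are assumed positive definite at real places.

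A \emph{frame} of $T$ consists of a matrix $A$ over the algebraic closure with ${}^tAA=T$, together with a continuous family of lifts $\alpha_\sigma\in\mathrm{Pin}_n$ of $A\sigma(A)^{-1}$. The parity of $\alpha_\sigma$ is $(\det T)(\sigma)$. Define a $2$-cocycle $\kappa$ by $\alpha_\sigma\sigma(\alpha_{\sigma'})=(-1)^{\kappa(\sigma,\sigma')}\alpha_{\sigma\sigma'}$.

\begin{defn}
An orientation of $T$ is a triple $o=(A,\alpha,\beta)$, where $(A,\alpha)$ is a frame and $\beta$ is a $2$-cochain with $\partial\beta=\kappa\cup\chi$.
\end{defn}

Orientations exist. Indeed $H^3(F_v,\Z/2)=0$ for finite $v$, the group $H^3(F,\Z/2)$ injects into the product over the real places (Tate), and $\kappa$ is a coboundary at those places.

Given two orientations of $T$, lift $A'A^{-1}$ to $\tilde g\in\mathrm{Pin}_n$ and define $b$ by
\begin{equation}\label{b}
\alpha'_\sigma=(-1)^{b(\sigma)}\tilde g\,\alpha_\sigma\,\sigma(\tilde g)^{-1}.
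\end{equation}
Then $\kappa'=\kappa+\partial b$, so $\beta'+\beta+b\cup\chi$ is a cocycle. Over $F_v$, its class in $\mathrm{Br}(F_v)[2]=\{\pm1\}$ is denoted $\langle o',o\rangle$. We have $\langle o'',o\rangle=\langle o'',o'\rangle\langle o',o\rangle$. For global orientations, reciprocity gives
\begin{equation}\label{prod}
\prod_v\langle o',o\rangle_v=1 .
\end{equation}

For $a\in\GL_n(F)$, the triple $oa=(Aa,\alpha,\beta)$ orients $T[a]$, and $\langle o'a,oa\rangle=\langle o',o\rangle$. So we may also speak of orientations of quadratic spaces. If $a$ is the reflection in $y$, the choice $\tilde g=Ay/\sqrt{T[y]}$ gives $b=(T[y])+(\det T)$. Hence
\begin{equation}\label{spin}
\langle oh,o\rangle=\chi(\sn h)\qquad(h\in\SO(T)).
\end{equation}

At a split place, $o_\can$ is any orientation with $\beta=0$. At a real place it is any orientation with $A$ real, $\alpha=1$ and $\beta=0$. At an odd finite place unramified in $E$, call $o$ \emph{unramified} if $A\in\GL_n(\OO^{\rm ur})$ and $\alpha,\beta$ come from the maximal unramified extension. In each of these three cases any two choices have $\langle o',o\rangle=1$. In the last case this is because $H^2(\hat\Z,\Z/2)=0$. A global orientation is unramified almost everywhere.

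\subsection{The fibres of $Y$}

Let $S\in\Sym_{n-1}$ be nonsingular, and put
\[
s=\det S,\qquad\lambda=c/s,\qquad V_S=(F^{n-1},S)\perp(E,\lambda N).
\]
The points of $Y$ with upper left block $S$ are the points $((S\oplus\lambda Nz)[a_x],z)$ with $(x,z)\in V_S$ and $Nz\ne0$. The last diagonal entry of this matrix is $Q(x,z)$.

Fix a frame $(A,\alpha)$ of $S$, a root $\sqrt\lambda$, and a cochain $\beta_0$ with $\partial\beta_0=(\kappa_S+(s)\cup(\lambda))\cup\chi$. With roots $r_0,r_1$ for $z$, put
\begin{equation}\label{oz}
o_z=o_z^S=\bigl(A\oplus\sqrt\lambda\,r_0r_1,\ \ e_n^{(\lambda Nz)}\alpha,\ \ \beta_0+(s)\cup b_z\bigr).
\end{equation}
The cocycle of this frame is $\kappa_S+(s)\cup(\lambda Nz)$. By \eqref{db}, $o_z$ is an orientation of $S\oplus\lambda Nz$.

\begin{lem}\label{fib}
Over $F_v$ the following hold.
\begin{enumerate}
\item Changing the roots of $z$ changes $o_z$ by the sign $1$. Changing the other choices changes it by a sign independent of $z$.
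\item $\langle o_{uz},o_z\rangle=\eta_s(u)$ for $u\in E^1$, and $\langle o_{tz},o_z(1\oplus t)\rangle=(s,t)$ for $t\in F^\times$.
\item For $a\in\GL_{n-1}$, the sign $\langle o^{S[a]}_{z\det a},o^S_z(a\oplus1)\rangle$ is independent of $z$.
\item $\langle o_z,o_\can\rangle$ is a constant times $(s,z_1)$ at a split place, and is constant at a real place.
\end{enumerate}
\end{lem}

\begin{proof}
Changing one root adds $(s)\cup\chi$ to $\beta$. It also reflects the frame, with $\tilde g=e_n$ and $b=(s)$. The two changes cancel. If the frame of $S$ is changed by $\tilde g$ of parity $\varepsilon$, the part of $b$ that depends on $z$ is $\varepsilon(Nz)$, and $(Nz)\cup\chi$ is a coboundary. Changes of $\sqrt\lambda$ and $\beta_0$ give constants. This proves (1). The other statements follow from $b_{uz}=b_z+(Ny)$ and $b_{tz}=b_z+(t)$, from $b_z=(z_1)$ at a split place, and from the choice $r_1=\bar r_0$ at a real place.
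\end{proof}

\section{Fourier expansions and Kirillov models}

\subsection{Local models}

We use the following result from \cite[\S\S1--4, 12]{JL}.

\begin{lem}\label{JL}
Let $K$ be a quadratic \'etale algebra over a $p$-adic field $F$, let $\theta$ be a unitary character of $K^\times$, and let $t_0\in F^\times$. Attach to $\Psi\in\Sc(K)$ the function
\[
t_0N\xi\longmapsto|N\xi|^{1/2}\int_{K^1}\Psi(u\xi)\theta(u\xi)\,du,
\]
extended by zero to $F^\times$. This is an $\SL_2$-map from the Weil representation of $(K,t_0N)$ onto the functions supported in $t_0N(K^\times)$ in the Kirillov model of a representation $\pi(\theta)$ of $\GL_2$. The Kirillov model is the direct sum of these spaces over $t_0\in F^\times/N(K^\times)$. The representation $\pi(\theta)$ depends only on the Weil group representation $\Ind\theta$.
\end{lem}

A \emph{section of type $\mu$} over $F_v$ is a function $f(o,z)$, where $(T,z)\in Y$ and $o$ orients $T$, such that
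\[
f(o',uz)=\langle o',o\rangle\mu(u)f(o,z)\qquad(u\in E^1).
\]
Then $|f|$ depends only on $T$. Let $\mathcal H$ be the Hilbert space of sections with $\int|f|^2dT<\infty$. The group $P$ acts on sections, and unitarily on $\mathcal H$, by
\begin{equation}\label{P}
n(B)f=\psi(\tr BT)f,\qquad m(a)f(o,z)=\nu(a)|\det a|^{\frac{n+1}2}f(oa,z\det a).
\end{equation}

The restriction of $f$ to a fibre is $f_S(x,z)=f(o_za_x,z)$. By Lemma \ref{fib} it transforms under $E^1$ by $\mu_S=\mu\eta_s$. Let $\Kc_S$ be the space of functions
\[
\Phi^\flat(x,z)=\int_{E^1}\Phi(x,uz)\mu_S(u)^{-1}du,\qquad\Phi\in\Sc(V_S),\ Nz\ne0 .
\]
The Weil representation $\omega$ of $G_1$ descends to $\Kc_S$. This is clear if $E^1$ is compact, and follows from Lemma \ref{JL} otherwise.

\begin{defn}
A \emph{model of type $\mu$} is a representation of $G$ on a space of sections which extends \eqref{P}, and for which $f\mapsto f_S$ is a $G_1$-map into $\Kc_S$ for every $S$. At finite places we also require it to be smooth and contained in $\mathcal H$.
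\end{defn}

The next proposition is proved in \S\S4--6.

\begin{prop}\label{local}
\begin{enumerate}
\item At each finite place there is a model $\Pi_v$ of type $\mu_v$ which is dense in $\mathcal H$.
\item At a real place the sections $f_Z(o_\can,z)=z^ke^{2\pi i\tr TZ}$, with $Z$ in the Siegel upper half space, span a model. In it $gf_Z=j(g,Z)^{-n-1-2k}f_{gZ}$, where $j$ is the automorphy factor of weight $\frac12$.
\item For almost all $v$ there is a spherical Hecke eigenvector $f_v^0\in\Pi_v$ with the parameter stated in the Main Theorem. It is supported on integral $T$, equals $1$ on unramified orientations when $z$ is a unit, and satisfies $|f^0_v|\le|\det T|^{-C_n}$ with $C_n$ depending only on $n$.
\end{enumerate}
\end{prop}

\subsection{The global sum}

Let $f=\otimes f_v$ be a product of sections over all places, with $f_v=f^0_v$ almost everywhere. Put $f(T)=\prod_vf_v(o,z)$, which is well defined by \eqref{prod}. Put $\Theta(f)=\sum_Tf(T)$, the sum being over totally positive $T$ with $\det T\in cN(E^\times)$.

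\begin{lem}\label{conv}
The sum $\Theta(f)$ converges absolutely if $f_v=f_{Z_v}$ at real places and, at finite places, $f_v$ is a $P$-smooth vector of $\mathcal H$. The convergence is locally uniform in $Z$.
\end{lem}

\begin{proof}
Smoothness under the $n(B)$ confines $T$ to a compact set at each finite place. For such $T$, the orbit of $T$ under a fixed open subgroup of $\GL_n$ contains $T+\varpi^r\det T\cdot\Sym_n(\OO)$, with $r$ fixed, by Hensel's lemma. As $|f_v|$ is constant on a small enough orbit,
\begin{equation}\label{bound}
|f_v(T)|^2\le\|f_v\|^2\,|\varpi^r\det T|^{-n(n+1)/2}.
\end{equation}
With Proposition \ref{local}(3), this shows that $T$ runs through a lattice and that $|f(T)|$ is at most a polynomial in $T$ times $|q^T|$.
\end{proof}

\begin{lem}\label{poisson}
Suppose $\mu^2\neq1$ and $S\gg0$. Let $f,f'$ be products of sections, both equal to $f_v^0$ almost everywhere. Assume $f_{v,S}\in\Kc_S$ and $f'_{v,S}=\omega(w)f_{v,S}$ for all $v$. Then the sums of $f(T)$ and of $f'(T)$ over the $T$ with upper left block $S$ converge absolutely and are equal.
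\end{lem}

\begin{proof}
Make the choices in \eqref{oz} over $F$. For almost all $v$, the function $f^0_{v,S}$ is $1_{\OO^{n-1}}(x)$ times a function of $z$ which is fixed by $\SL_2(\OO)$ and has value $1$ at $1$. An unramified representation of $\GL_2$ has a single $\SL_2(\OO)$-fixed line. So Lemma \ref{JL} gives $f^0_{v,S}=(1_{V_S(\OO)})^\flat$. Therefore $f_S=\Phi^\flat$ with $\Phi\in\Sc(V_S(\A))$, and the first sum equals
\[
\int_{E^1(F)\backslash E^1(\A)}\ \sum_{(x,z)\in V_S(F)}\Phi(x,uz)\,\mu_S(u)^{-1}du .
\]
The terms with $z=0$ integrate to zero, because $\mu_S\ne1$. By Poisson summation we may replace $\Phi$ by $\omega(w)\Phi$.
\end{proof}

\begin{proof}[Proof of the Main Theorem, given Proposition \ref{local}]
The functional $\Theta$ on the tensor product of the models is invariant under $P(F)$, by \eqref{P}. Every $T\gg0$ has upper left block $S\gg0$, so $\Theta$ is invariant under $w$ by Lemma \ref{poisson}. These elements generate $\mathrm{Sp}_{2n}(F)$.

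It follows that $\Ec(f)(Z)=\Theta(f\otimes f_Z)$ is a holomorphic modular form of the stated weight, and that $\Ec$ is equivariant. Every translate of $\Ec(f)$ has only nonsingular coefficients, so $\Ec(f)$ is a cusp form. The Hecke eigenvalues are those of $f_v^0$.

If all of $\Pi_v$ vanished at $T$, it would vanish on the open $\GL_n$-orbit of $T$, contrary to density. Hence $a_f(T)\neq0$ for some $f$.
\end{proof}

\section{Local matching}

\subsection{A formula for $f_\varphi$}

Let $V$ have dimension $n+1$, with a basis whose Gram matrix has determinant $D$. Fix an orientation $o_V$ of this matrix, roots $\sqrt c$ and $\sqrt D$, and a cochain $\gamma$ with $\partial\gamma=(-D)\cup(c)\cup\chi$.

Let $(T,z)\in Y$ and $t=\det T$. For $x\in V^n$ with $Q(x)=T$, define $y\in V$ by $(y,\cdot)=D\det(x,\cdot)$, and put $\hat x=(x,y)$. Then
\[
Q(\hat x)=T\oplus Dt,\qquad\widehat{hx}=h\hat x\ \ (h\in\SO(V)),\qquad\widehat{xa}=\hat x(a\oplus\det a).
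\]

For a fourth root $\varrho$ of $t$, define $\epsilon_t$ by $\sigma\varrho=i^{(t)(\sigma)+2\epsilon_t(\sigma)}\varrho$, where $(t)(\sigma)\in\{0,1\}$. Adding exponents modulo $4$ gives
\begin{equation}\label{eps}
\partial\epsilon_t=(-t)\cup(t),\qquad\epsilon_{tt'}=\epsilon_t+\epsilon_{t'}+(t)\cdot(t').
\end{equation}
Given an orientation $o=(A,\alpha,\beta)$ of $T$, choose $\varrho$ and the roots of $z$ so that $\varrho^2=\det A=\sqrt c\,r_0r_1$. Put
\[
\hat o=\bigl(A\oplus\sqrt D\det A,\ \ \alpha\,e_{n+1}^{(Dt)},\ \ \beta+\gamma+\epsilon_t\cup\chi+(-D)\cup b_z\bigr).
\]
The cocycle of this frame is $\kappa+(Dt)\cup(t)$. By \eqref{db} and \eqref{eps}, $\hat o$ orients $T\oplus Dt$.

\begin{lem}\label{hat}
We have $\langle\hat o',\hat o\rangle=\langle o',o\rangle$. Replacing $z$ by $uz$ changes $\hat o$ by the sign $\eta_{-D}(u)$. If $\widehat{oa}$ is formed with $z\det a$, then $\langle\widehat{oa},\hat o(a\oplus\det a)\rangle=(\det a,-dD)$.
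\end{lem}

\begin{proof}
Let $\tilde g$ in \eqref{b} have parity $\varepsilon$. For the extended frames use $\tilde ge_{n+1}^\varepsilon$. Then $b$ changes by $\varepsilon(D)$, while $\epsilon_t$ changes by $\varepsilon(-1)$ and $b_z$ by $\varepsilon\chi$. These three contributions cancel. The second claim follows from $b_{uz}=b_z+(Ny)$. In the third, the frames agree, and both $\epsilon_t$ and $b_z$ change by $(\det a)$.
\end{proof}

For $\varphi\in\Sc(V^n)$ put
\begin{equation}\label{fphi}
f_\varphi(o,z)=\Delta(x,o,z)\int_{\SO(V)}\varphi(hx)\chi(\sn h)\,dh,\qquad
\Delta(x,o,z)=\langle\hat o,o_V\hat x\rangle,
\end{equation}
and put $f_\varphi(o,z)=0$ if $V$ does not represent $T$. The group $\SO(V)$ is simply transitive on the possible $x$, and by \eqref{spin} the choice of $x$ does not matter. By Lemma \ref{hat} and \eqref{nu}, $f_\varphi$ is a section of type $\eta_{-D}$, and $\varphi\mapsto f_\varphi$ is $P$-equivariant. At split and real places the definition of $\hat o$ gives
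\begin{equation}\label{hatcan}
\langle\hat o,o_\can\rangle=\text{const}\cdot\langle o,o_\can\rangle\,(-D,z_1),
\end{equation}
where the last factor is omitted at real places.

\subsection{The transfer factor on a fibre}

For the rest of \S4, $F$ is $p$-adic and $E$ is a field. Let $x_S\in V^{n-1}$ have Gram matrix $S$. Its orthogonal complement $V'$ is a free module of rank one over $K=F[\sqrt{-Ds}]$.

Choose finite order characters $\theta_K$ of $K^\times$ and $\theta_E$ of $E^\times$ such that $\Ind\theta_K\simeq\Ind\theta_E$, and such that their compositions with the norms from $K\otimes E$ agree. If $K$ is split, take $(\chi,1)$ and $1$. If $K\simeq E$, take $1$ and $1$. Otherwise, embed $\mathrm{Gal}(KE/F)$ in $\mathrm{PGL}_2(\mathbb C)$ and lift by Tate's theorem \cite{S2}. The lift is induced from both fields and is scalar over $KE$. This last construction also works over number fields.

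\begin{lem}\label{transfer}
Let $x_0\in V'$ and $z_0\in E^\times$ satisfy $Q(x_0)=\lambda Nz_0=t_0$. If $\xi\in K^\times$ and $\zeta\in E^\times$ have the same norm $\tau$, then
\[
\Delta\bigl((x_S,\xi x_0),o_{\zeta z_0},\zeta z_0\bigr)=\theta_K(\xi)\theta_E(\zeta)^{-1}\,\Delta\bigl((x_S,x_0),o_{z_0},z_0\bigr).
\]
\end{lem}

\begin{proof}
Multiplying $x_0$ by $\xi$ also multiplies $y$ by $\xi$. So the ratio of the two signs is $\langle\hat o_{\zeta z_0},\hat o_{z_0}(1\oplus R_\xi)\rangle$, where $R_\xi$ is the matrix of $\xi$ in the basis $x_0,y$.

We first compute a cocycle for this sign. Take $\sqrt\lambda=\sqrt c/\det A$ in \eqref{oz}. Choose roots $r_0,r_1$ for $\xi$, and roots for $\zeta$, with the same product $\varrho^2$. The two frames differ by a rotation of the last two coordinates with eigenvalues $(r_0/r_1)^{\pm1}$. Put $\mathbf j=e_ne_{n+1}$, and identify $\bar F[\mathbf j]$ with $\bar F^2$ by $\mathbf j\mapsto(i,-i)$. With the embeddings of $K$ suitably labelled, the rotation lifts to $\tilde g=(r_0/\varrho,r_1/\varrho)$.

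The lifts in the two frames are
\[
\alpha^0=e_n^{(t_0)}\alpha\,e_{n+1}^{(Dst_0)},\qquad
e_n^{(\tau)}\alpha^0e_{n+1}^{(\tau)}=(-1)^{(\tau)\cdot(st_0)}\,\mathbf j^{(\tau)}\alpha^0 .
\]
Conjugation by $\alpha^0_\sigma$ multiplies $\mathbf j$ by $(-1)^{(Ds)(\sigma)}$. Hence $g\mapsto\alpha^0_\sigma\sigma(g)(\alpha^0_\sigma)^{-1}$ interchanges the two factors of $\bar F^2$ exactly when $\chi_K(\sigma)=1$. Put $b'_\xi=b_\xi+\chi_K\cdot(\tau)$, so that $\sigma r_{\chi_K(\sigma)}=(-1)^{b'_\xi(\sigma)}r_0$. Then
\[
\tilde g\,\alpha^0_\sigma\,\sigma(\tilde g)^{-1}=(-1)^{b'_\xi+\epsilon_\tau}\,\mathbf j^{(\tau)}\alpha^0_\sigma,
\]
and the cochain in \eqref{b} is $b=b'_\xi+\epsilon_\tau+(\tau)\cdot(st_0)$. By \eqref{eps}, the third components of the two orientations differ by
\[
(s)\cup b_\zeta+(-D)\cup b_\zeta+\bigl(\epsilon_\tau+(\tau)\cdot(st_0)\bigr)\cup\chi .
\]
The ratio is therefore the class of
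\begin{equation}\label{massey}
M(\xi,\zeta)=\chi_K\cup b_\zeta+b'_\xi\cup\chi .
\end{equation}

This class is a character of the group of pairs with $N\xi=N\zeta$. On a scalar pair $(t,t)$ it is $\chi_K(t)\chi(t)$. This equals $\theta_K(t)/\theta_E(t)$, as one sees by comparing determinants of the induced representations.

Next let $\xi,\zeta$ be the two norms of a unit of $K\otimes E$. Choose square roots $r_{ij}$ of its four images in $\bar F$, and define $c_{ij}$ by $\sigma r_{ij}=(-1)^{c_{ij}(\sigma)}r_{i+\chi_K(\sigma),\,j+\chi(\sigma)}$. Then $b_\xi=c_{00}+c_{01}$, $b_\zeta=c_{00}+c_{10}$ and $(\tau)=\sum c_{ij}$. Expanding the coboundaries gives
\begin{align*}
\partial c_{00}&=b_\zeta\cup\chi_K+b_\xi\cup\chi+(\tau)\cup(\chi_K\cdot\chi),\\
\partial(\chi_K\cdot b_\zeta)&=\chi_K\cup b_\zeta+b_\zeta\cup\chi_K+(\chi_K\cdot(\tau))\cup\chi+(\tau)\cup(\chi_K\cdot\chi).
\end{align*}
The sum is $M(\xi,\zeta)$. So $M$ is trivial on these pairs, and so is $\theta_K/\theta_E$.

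Finally, the norms of $\xi+\zeta\in K\otimes E$ are $t\xi$ and $t\zeta$, where $t=\Tr\xi+\Tr\zeta$. The two characters thus agree on the dense open set $t\neq0$, and hence everywhere.
\end{proof}

\begin{prop}\label{match}
The sections $f_\varphi$ form a model of type $\eta_{-D}$, and $\varphi\mapsto f_\varphi$ is $G$-equivariant.
\end{prop}

\begin{proof}
Fix $S$. If there are no $x_S,x_0,z_0$ as above, then $(f_\varphi)_S=0$ for all $\varphi$. Otherwise integrate first over $\SO(V')=K^1$ in \eqref{fphi}. On this group $\chi\circ\sn=\theta_K$, by Lemma \ref{transfer} with $\zeta=1$. The remaining integral is over the closed orbit of $x_S$, and is a finite sum. Thus
\[
(f_\varphi)_S(x,\zeta z_0)=\theta_E(\zeta)^{-1}\int_{K^1}\Phi(x_Sx+u\xi x_0)\,\theta_K(u\xi)\,du,
\]
where $\Phi(y)=\sum_ic_i\varphi(h_ix_S,h_iy)$, and the value is zero if $N\zeta\notin N(K^\times)$. The group $G_1$ acts only on the last variable of $\varphi$. So the same $c_i,h_i$ serve for $\omega(g)\varphi$, $g\in G_1$, and they produce $\omega(g)\Phi$.

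By Lemma \ref{JL} for $K$, the integral times $|N\xi|^{1/2}$ is a $G_1$-map from $\Sc(V)$ to the tensor product of $\Sc(F^{n-1})$ with the Kirillov model of $\pi(\theta_K)=\pi(\theta_E)$. By the same lemma for $E$, restricting to $t_0N(E^\times)$ and dividing by $|N\zeta|^{1/2}\theta_E(\zeta)$ is a $G_1$-map into $\Kc_S$. So $\varphi\mapsto(f_\varphi)_S$ is a $G_1$-map into $\Kc_S$.

A $P$-smooth section is determined by its restrictions to the fibres. Hence the kernel of $\varphi\mapsto f_\varphi$ is stable under $G_1$ as well as $P$, and so under $G$.

Lastly, $|f_\varphi|$ is bounded by a multiple of the density of $Q_*(|\varphi|dx)$. The Fourier transform of this density is a multiple of $B\mapsto\omega(Jn(B))|\varphi|(0)$, where $J$ is the long Weyl element. This is the restriction to the big cell of a vector in a unitarily induced representation. It is therefore square integrable, and $f_\varphi\in\mathcal H$.
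\end{proof}

\section{Nonarchimedean local models}

\subsection{$\chi=1$}\label{split}

Let $I(\eta)$ be the representation of $G$ obtained by normalized induction from the character $\nu\cdot(\eta\circ\det)$ of $P$. For nonsingular $T$ put
\[
W_T(\phi)=\int_{\Sym_n}\phi(Jn(B))\psi(-\tr BT)\,dB .
\]
The integrals over large lattices stabilize, and $W_T$ is entire under unramified twists of $\eta$ \cite{Ka,IY}. For $\phi\in I(\mu^{-1})$ define
\[
f_\phi(o_\can,z)=\mu(z_1)W_T(\phi).
\]

\begin{prop}
The sections $f_\phi$ form a model $\Pi_v\simeq I(\mu^{-1})$ of type $\mu$, dense in $\mathcal H$.
\end{prop}

\begin{proof}
A change of variables gives $P$-equivariance. Restriction to the big cell identifies the unitary completion of $I(\mu^{-1})$ with $L^2(\Sym_n)$, and $W_T$ is the Fourier transform. This gives injectivity and density.

What remains is the Fourier--Jacobi computation of \cite{IY}, which we recall. Let $U$ be the unipotent radical of the parabolic subgroup with Levi factor $\GL_{n-1}\times\SL_2$. Write $J=J'w$, and for $g\in UG_1$ put
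\[
R(g)=\int_{\Sym_{n-1}}\phi(J'n(B\oplus0)g)\,\psi(-\tr BS)\,dB .
\]
On the left, $R$ transforms under $n(B)$ by $\psi(\tr B(S\oplus0))$, and under $m(1\oplus t)$ by $\nu(t)\mu(t)^{-1}|t|^{(n+1)/2}$. By \eqref{nu} and induction in stages, such functions form the representation $\omega_S\otimes I_1(\mu_S^{-1})$. Here $\omega_S$ is the Schr\"odinger--Weil representation on $\Sc(F^{n-1})$, and $I_1$ is a principal series of $\SL_2$.

Write $R(g)=\sum_i\omega_S(g)\Phi_i(0)\,\phi_i(g)$. Integrate over the remaining entries of $B$ and use Fourier inversion. Up to a constant this gives
\[
W_{(S\oplus t)[a_x]}(\phi)=\sum_i\Phi_i(x)W_t(\phi_i).
\]
The interchange of integrals is valid after a large unramified twist of $\mu$, and the identity follows in general by continuation.

By Lemma \ref{fib}(4), $(f_\phi)_S(x,z)$ is a constant times $\sum_i\Phi_i(x)\mu_S(z_1)W_{\lambda Nz}(\phi_i)$. The function $|t|^{1/2}W_t(\phi_i)$ is the Kirillov function of $\phi_i$ in $\pi(\theta)$, where $\theta(z)=\mu_S(z_1)^{-1}$. By Lemma \ref{JL}, $\phi\mapsto(f_\phi)_S$ is a $G_1$-map into $\Kc_S$.
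\end{proof}

At a split place the orbital integral in \eqref{fphi} is a local density. It is therefore a fixed multiple of $W_T(\phi)$, where $\phi(g)=\omega(g)\varphi(0)$ lies in $I(\eta_{-D})$. By \eqref{hatcan}, $\varphi\mapsto f_\varphi$ is an equivariant map into $\Pi_v$ here too.

\subsection{The unramified vectors}

Let $v$ be odd, with $E,\psi,\mu$ unramified and $c$ a unit. For a self-dual lattice $\Lambda$ of rank $n+1$, let $\Den_\Lambda(T,X)\in\Z[X]$ be the normalized Siegel series \cite[\S1.2]{LZ}. Its value at $X=|\varpi|^r$ is the density of representations of $T$ by the sum of $\Lambda$ and $r$ hyperbolic planes, divided by the same density for unimodular $T$. It is thus the normalized $W_T$ of a spherical vector. The value $\Den_\Lambda(T,1)$ counts the lattices $h\Lambda$ that contain $x$. We omit $\Lambda$ when it is the standard lattice of $V_0$.

If $v$ is split, let $f^0$ be the spherical vector
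\[
f^0(o_\can,z)=\mu(z_1)\Den(T,\mu(\varpi)^{-1}).
\]
If $v$ is inert, then $\mu=1$. Choose any self-dual $\Lambda$ and put $f^0=f_\varphi$ with $\varphi=1_{\Lambda^n}$. Here we use a basis of $\Lambda$, unramified $o_V$ and $\gamma$, and the measure with $\mathrm{vol}\,\SO(\Lambda)=1$.

In both cases $f^0$ has the support and normalization required in Proposition \ref{local}(3). At a split place its parameter is read off from $I(\mu^{-1})$. At an inert place it is the unramified theta lift \cite{R,Ku1} of the parameter of $\chi\circ\sn$. This is $(1\oplus\chi)\boxtimes S_n$, with the extra summand $\chi$ if $n$ is odd.

For the bound it suffices to bound $\Den_\Lambda(T,X)$ on $|X|=1$. Apply \eqref{bound} with $r=1$. The spherical vector has squared norm at most $2^n$ on the big cell. The normalizing density is a product of at most $n$ factors $1\pm|\varpi|^iX^j$ with $i\ge1$. So $\|\Den_\Lambda(\cdot,X)\|$ is bounded in terms of $n$. If $T$ is not unimodular, the constants are absorbed by a power of $|\det T|^{-1}$. This proves Proposition \ref{local}(3) for the models constructed so far.

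\subsection{$\chi\ne1$}\label{ram}

Let $v$ be a nonsplit finite place, and let $\mu_v$ be arbitrary. We have $dT=|s|\,dS\,dx\,dt$, and the norm carries Haar measure on $E$ to Haar measure on its image. So $\mathcal H$ is the direct integral over $S$ of the $\mu_S$-parts of $L^2(V_S)$. Let $G_1$ act on $\mathcal H$ by the Weil representation on each fibre.

By Lemma \ref{fib}(2) and \eqref{nu}, this agrees with \eqref{P} on $G_1\cap P$. The group $U$ acts on each fibre by the Schr\"odinger representation. By Lemma \ref{fib}(3), $\GL_{n-1}$ permutes the fibres through isometries and scalars, so it commutes with $G_1$. Thus the parabolic subgroup with radical $U$ acts on $\mathcal H$, compatibly with $P$.

By a theorem of Tits \cite[II.1.7]{S1}, $G$ is the amalgam of its standard parabolic subgroups of semisimple rank one and the normalizer of the torus. All braid relations but one lie inside our two parabolic subgroups. Let $\iota\in\GL_n$ interchange the last two coordinates, and put $w'=m(\iota)wm(\iota)^{-1}$. The action extends to $G$ provided that
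\begin{equation}\label{braid}
ww'=w'w\quad\text{on }\mathcal H .
\end{equation}
For $n=1$ there is nothing to prove.

Let $Y'\supset Y$ be the set of $(T,z)$ with $\det T=cNz$ and $\operatorname{rank}T\geq n-1$. Let $Y_1\subset Y'$ be the open set where the upper left block is nonsingular. Each $S$ gives a map
\[
p_S:\GL_n\times E\to Y',\qquad p_S(a,z)=\bigl((S\oplus\lambda Nz)[a],\,z\det a\bigr).
\]
Call a section $f$ \emph{regular} at $y\in Y'$ if, for every $S$, the function $f(o^S_za,z\det a)$, defined for $z\neq0$, is constant near each point of $p_S^{-1}(y)$.

\begin{lem}\label{reg}
Let $y=p_{S}(a_1,z')$. Suppose that $f(o^S_zra_1,z\det ra_1)$ is constant for $z$ near $z'$ and $r$ near $1$ of the form $(r_0\oplus1)a_x$. Then $f$ is regular at $y$.
\end{lem}

\begin{proof}
Let also $y=p_{S^*}(a_2,z'')$, and let $(a,z^*)$ be near $(a_2,z'')$. The orbit of $S$ is open. So we can write $p_{S^*}(a,z^*)=p_S(ra_1,z)$, with $(r,z)$ near $(1,z')$ and $r$ of the stated form. The matrix $g=ra_1a^{-1}$ is near $g_0=a_1a_2^{-1}$. It carries $S\oplus\lambda Nz$ to $S^*\oplus\lambda^*Nz^*$, and $z^*=z\det g$. We must show that $\langle o^S_zg,o^{S^*}_{z^*}\rangle$ is constant.

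Suppose $z'\neq0$. The map $F^\times\times E^1\to E^\times$ is open, so Lemma \ref{fib}(2) reduces us to $z=z'$ and $z^*=z''$. Then $gg_0^{-1}$ is a rotation near $1$. It has trivial spinor norm, and \eqref{spin} applies.

Suppose $z'=0$. Then $g_0$ preserves the radical, so $g_0=\left(\begin{smallmatrix}g_1&0\\ *&t_0\end{smallmatrix}\right)$ with $S[g_1]=S^*$. Put $t=\det g/\det g_1$. The matrix $h=g(g_1\oplus t)^{-1}$ lies in $\SO(S\oplus\lambda Nz)$ and tends to a unipotent matrix. By Zassenhaus' formula \cite{Z}, $\sn h=\det\frac{1+h}2$. This is near $1$, and so is a square. We may therefore replace $g$ by $g_1\oplus t$. Parts (2) and (3) of Lemma \ref{fib} now finish the proof.
\end{proof}

Let $\mathcal C$ be the space of regular sections with compact support in $Y'$. It is $P$-stable, and its elements are $P$-smooth vectors of $\mathcal H$. If $f\in\mathcal C$, every $f_S$ is a Schwartz function, so $wf$ is defined pointwise on $Y_1\cap Y$. It is invariant under an open subgroup of $\GL_{n-1}$. By Lemma \ref{reg} it is regular on $Y_1$. If moreover $f$ is supported in $Y_1$, its support meets only finitely many orbits of fibres under this subgroup, and so $wf\in\mathcal C$.

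\begin{proof}[Proof of \eqref{braid}]
The $f\in\mathcal C$ supported in $Y_1\cap Y_1\iota$ are dense in $\mathcal H$. Fix one. Then $wf$ and $w'f$ lie in $\mathcal C$, and both $ww'f$ and $w'wf$ are regular on $Y_1\cap Y_1\iota$. By weak approximation it suffices to compare them at a global point $(T_0,z_0)$ of $Y$ with $T_0\gg0$.

The product of the groups $E^1(F_{v'})$ over all nonsplit $v'$ is compact, and it injects into $E^1(F)\backslash E^1(\A)$. Hence there is an automorphic character $\mu'$ which is $\mu_v$ at $v$, is trivial at the other nonsplit finite places, and has $k=1$ at the real places.

At each finite $v'\neq v$, choose a model of type $\mu'_{v'}$ and a vector in it that is nonzero at $T_0$. Take $f^0_{v'}$ almost everywhere. At the remaining places use \S\ref{split}, or Proposition \ref{match} with $V=T_0\perp\langle-d\det T_0\rangle$. Let $f_1$ be the product of these vectors. At the real places use \S\ref{arch}. The elements $w$ and $w'$ commute on all these models. Put
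\[
\mathcal F(Z)=\Theta\bigl(f\otimes(ww')^{-1}(f_1\otimes f_Z)\bigr),
\]
which is continuous in $Z$. Apply Lemma \ref{poisson}, first conjugated by $m(\iota)$ and then as stated. The intermediate series converges absolutely by Lemma \ref{conv}. We obtain
\[
\mathcal F(Z)=\sum_S\Bigl(\sum_{T\text{ over }S}(ww'f\otimes f_1\otimes f_Z)(T)\Bigr).
\]
Here $S$ runs through a lattice, and each inner series and the outer series converge absolutely. In the other order we get the same formula with $w'wf$, with the terms grouped by the block $S'$ that omits the index $n-1$.

Thus $\mathcal F$ is periodic in all entries of $\mathrm{Re}\,Z$ other than the $(n-1,n)$ entry. Take its Fourier coefficient at $T_0$ in those entries. In the first formula integrate over the block of $S$ first, and in the second over the block of $S'$ first. The results are two absolutely convergent Fourier series in the remaining entry, and they are equal. Comparing their terms at $T_0$ gives $ww'f=w'wf$ at $(T_0,z_0)$.
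\end{proof}

So $G$ acts unitarily on $\mathcal H$. The action is continuous, since it is continuous on $P$ and on the conjugates of $P$. Let $\Pi_v$ be the dense subspace of smooth vectors.

A smooth $f$ is invariant under an open subgroup of $\GL_n$. So it has pointwise values, and the statements $f_S\in L^2(V_S)$ and $(gf)_S=\omega(g)f_S$, for $g\in G_1$, hold for every $S$. Smoothness under $U$ puts $f_S$ in $\Sc(F^{n-1})\otimes L^2(E)$. The form $N$ is anisotropic, so a $G_1$-smooth vector of $L^2(E)$ has compact support, as does its Fourier transform. Hence $f_S\in\Kc_S$, and $\Pi_v$ is a model. It contains every model of type $\mu_v$. This proves parts (1) and (3) of Proposition \ref{local}.

\section{Archimedean local models}\label{arch}

This section does not depend on \S5. The sections $f_Z$ are linearly independent, so $gf_Z=j(g,Z)^{-n-1-2k}f_{gZ}$ defines a representation on their span.

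For a positive definite $V$ of dimension $n+1$, the Gaussian $\varphi_Z(x)=e^{2\pi i\tr Q(x)Z}$ satisfies $\omega(g)\varphi_Z=j(g,Z)^{-n-1}\varphi_{gZ}$. Take $V=V_0$ and note that $j(m(a),Z)^{-2}=\det a$. This shows that our representation extends \eqref{P}.

Now take $V=V_S$. By Lemma \ref{fib}(4), $(f_Z)_S(x,z)=\pm z^k\varphi_Z(x_S,(x,z))$, where $x_S$ is the standard basis of $F^{n-1}$. The variable $z$ occurs only in the factor $z^ke^{2\pi i\lambda|z|^2Z_{nn}}$. Since $z^k$ is harmonic, Hecke's formula shows that $g\in G_1$ acts on this function as on the Gaussian, with the additional factor $j(g,Z)^{-2k}$. This proves Proposition \ref{local}(2), and completes the proof of the Main Theorem.

\section{The Siegel--Weil formulas}

\subsection{The value}

\begin{proof}[Proof of Theorem \ref{SW}]
Choose $o_V$ and $\gamma$ over $F$, and define $f_\varphi$ by \eqref{fphi} at each finite place. By Proposition \ref{match} and \S\ref{split}, this is an equivariant map into $\Pi(\eta_{-D})$.

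Let $T\gg0$. If $V$ does not represent $T$, both coefficients vanish, by Hasse--Minkowski. Otherwise choose $x\in V^n$ with $Q(x)=T$. Its stabilizer is generated by the reflection in $y$, where $Q(y)=D\det T$. Unfolding shows that the $T$-th coefficient of the lift of a character vanishes unless the character is trivial on this reflection at every place. For an extension of $\chi\circ\sn$, this means that the character is $\xi_{\det T}$. By the Hasse norm theorem, $\xi_{\det T}=\xi_c$ exactly when $\det T\in cN(E^\times)$.

In that case the coefficient is a fixed constant times the product of the integrals in \eqref{fphi}. By \eqref{prod} we have $\prod_v\Delta_v(x,o,z)=1$. By \eqref{hatcan}, the real factors of this product are constant multiples of $\langle o,o_\can\rangle_v$. So the coefficient is $C\,a_{f_\varphi}(T)$.
\end{proof}

\subsection{The derivative}\label{der}

We use the notation of Theorem \ref{ASW}. Let $\fl\mid\ell$ be the prime given by $\bar\Q\to\bar\Q_\ell$, and let the embedding at $p$ extend $E\subset\Q_p$. Choose $\gamma$ over $\Q$. At each nonsplit $q$ choose an orientation $o_{V,q}$, unramified for almost all $q$. Give the image of $\Uc_q$ in $\SO(V_q)$ volume $1$.

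There is an unramified Hecke character of $E$ which is $(y/\bar y)^k$ at infinity and takes the value $(\bar y_\fl/y_\fl)^{k/h_E}$ at every prime $\fl$. It is trivial on $\A_\Q^\times$, so it has the form $\mu_k(y/\bar y)$. It is also trivial at every nonsplit prime. We may therefore define $\Ec_k=\Ec(f)$, of type $\mu=\eta_{-D}\mu_k$, as follows. At nonsplit $q$ take $f_q=f_{\varphi_q}$. At split $\ell$ take the spherical vector
\[
f_\ell(o_\can,z)=(-D,z_1)\,\mu_k(z_1)\Den_{\Lambda_\ell}\bigl(T,(y_\fl/\bar y_\fl)^{k/h_E}\bigr).
\]
Then
\begin{equation}\label{ak}
a_k(T)=B(T)\,y_T^{k/h_E}\prod_{\ell\text{ split}}\Den_{\Lambda_\ell}\bigl(T,(y_\fl/\bar y_\fl)^{k/h_E}\bigr).
\end{equation}
Here $y_T=z^{h_E}\prod_\ell(\bar y_\fl/y_\fl)^{\operatorname{ord}_\fl z}$ is a unit in $\Q_p$, and
\[
B(T)=\langle o,o_\can\rangle_\infty\prod_{q\text{ nonsplit}}f_{\varphi_q}(o,z)\prod_{\ell\text{ split}}\langle o,o_\can\rangle_\ell(-D,z_1)_\ell\ \in\Z .
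\]
The positive definite space $T\perp\langle D\det T\rangle$ cannot be isometric to $V$ at all finite places, because the Hasse invariants differ at infinity. So some $V_q$ does not represent $T$, and the right side of \eqref{ak} vanishes at $k=0$.

Let $\det T$ be a $p$-adic unit. Then the factor at $p$ is $0$ or $1$. So $a_k(T)$ is an integral combination of powers $u^{k/h_E}$ with $u\in\Z_p^\times$. For these, $u^{k/h_E}\equiv1+(k/h_E)\log_pu\pmod{p^{2j}}$. Hence $a_k(T)/k$ tends, uniformly in $T$, to
\begin{equation}\label{aprime}
\sum_{\ell\ne p}\Den'_{\Lambda_\ell}(T,1)\,\log^-\fl\cdot B(T)\prod_{\ell'\neq\ell}\Den_{\Lambda_{\ell'}}(T,1).
\end{equation}
Restricting $\Ec_k$ to these $T$ replaces $f_p$ by a finite combination of its translates under the $n(B)$. The restricted series is therefore still a cusp form.

\subsection{The intersection numbers}

Fix a split prime $\ell$ and a supersingular point in characteristic $\ell$, with full level structure away from $\ell$. We use the following results of \cite{HP,LZ}.

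The special quasi-endomorphisms of the point form a positive definite space $V^{(\ell)}$. The level structure identifies $V^{(\ell)}(\A_f^\ell)$ with $V(\A_f^\ell)$. The completion along the supersingular locus is
\[
\GSpin(V^{(\ell)})(\Q)\backslash\mathrm{RZ}\times\GSpin(V)(\A_f^\ell)/\Uc^\ell .
\]
The connected components of $\mathrm{RZ}$ are indexed by $\Z$, and an element $g$ shifts them by $\operatorname{ord}_\ell\sn g$. The cycle $\mathcal Z(T,\varphi)$ is supported on this locus. It is the sum of the local cycles of those $x\in(V^{(\ell)})^n$ with $Q(x)=T$, weighted by $\varphi^\ell(g^{-1}x)$. On each connected component the local intersection number is $-\Den'_{\Lambda_\ell}(T,1)$ \cite[Theorem 1.2.1]{LZ}.

Give a point the sign $+1$ or $-1$ according as it lies over $\fl$ or $\bar\fl$. Translation by $g\in\GSpin(V)(\A_f^\ell)$ multiplies the sign by $\chi(\sn g)$. This factor is $1$ on $\GSpin(V^{(\ell)})(\Q)$, since spinor norms there are positive and $\chi_\ell=1$. That group is transitive on the components of $\mathrm{RZ}$. So the sign on $\mathrm{RZ}\times\{g\}$ is $s_\ell\,\chi(\sn g)$, where $s_\ell$ is the sign of the base point. The stabilizer of $x$ is the centre, and unfolding gives
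\begin{equation}\label{geo}
\Int_\fl-\Int_{\bar\fl}=-C_0\,s_\ell\,\Den'_{\Lambda_\ell}(T,1)\int_{\SO(V)(\A_f^\ell)}\varphi^\ell(hx)\chi(\sn h)\,dh .
\end{equation}
The constant $C_0=2[\A_f^\times:\Q^\times(\Uc\cap\A_f^\times)]$ does not depend on $\ell$.

If $V^{(\ell)}$ does not represent $T$, then both the intersection numbers and the $\ell$-th term of \eqref{aprime} vanish. Otherwise, by \eqref{fphi} and \eqref{hatcan}, that term is $\Den'_{\Lambda_\ell}(T,1)\log^-\fl$ times the integral in \eqref{geo}, times a fixed sign, times
\[
\varepsilon_\ell=\prod_{q\text{ nonsplit}}\langle\hat o,o_{V,q}\hat x\rangle_q\prod_{v\text{ split or real}}\langle\hat o,o_\can\rangle_v .
\]
For the base points used below, the volume form of $V$ is rational on $V^{(\ell)}$. Then $\hat x$ is rational, and $\hat o\hat x^{-1}$ is a global orientation of $V^{(\ell)}$. By \eqref{prod}, any other global orientation gives the same product. So $\varepsilon_\ell$ depends only on the base point and the $o_{V,q}$. It does not depend on $T$, $x$, $z$, $c$ or $\gamma$.

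The ratio of the $\ell$-th terms on the two sides of Theorem \ref{ASW} is thus a fixed constant times $s_\ell\varepsilon_\ell$. The theorem follows from the next lemma.

\begin{lem}\label{recip}
For any two split primes $\ell\ne\ell'$ there are such base points with $s_\ell=s_{\ell'}$ and $\varepsilon_\ell=\varepsilon_{\ell'}$.
\end{lem}

\begin{proof}
By weak approximation we can write $V=V_1\perp W$, where $W$ is a negative plane such that $\ell$ and $\ell'$ are inert in $K=\Q(\sqrt{-\det W})$. As base points take the two reductions of the CM point defined by $W$. This $\bar\Q$-point gives a single embedding $E\to\bar\Q$, so $s_\ell=s_{\ell'}$.

The Kuga--Satake variety of the CM point is isogenous to a power of an elliptic curve $\mathbf A/\bar\Q$ with complex multiplication by $K$. On its homology $V_1$ acts $K$-linearly and $W$ acts antilinearly. Fix an antilinear involution $j_0$ of $H_1(\mathbf A,\Q)$.

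Let $\sigma$ be an arithmetic Frobenius element at $\ell$ which fixes the $\ell$-power roots of unity. It corresponds to $\ell$ under local reciprocity, which we normalize arithmetically. Choose an isogeny $\phi:\mathbf A^\sigma\to\mathbf A$. On the adelic Tate module $\phi\sigma$ is antilinear, so $\phi\sigma=\xi j_0$ with $\xi\in\A_{K,f}^\times$. Put $a=\ell\deg\phi$. The Weil pairing gives
\begin{equation}\label{norm}
N\xi_q=-a\quad(q\neq\ell),\qquad N\xi_\ell=-a/\ell .
\end{equation}
Away from $\ell$, the map $\phi\sigma$ is induced by an endomorphism of the reduction of $\mathbf A$, namely $\phi$ composed with Frobenius. So $V_1\perp\xi W\subset V(\A_f^\ell)$ consists of quasi-endomorphisms of the reduced Kuga--Satake variety. By dimension it equals $V^{(\ell)}$. By \eqref{norm}, the volume form is rational on it.

Define $\sigma',\phi',\xi',a'$ in the same way for $\ell'$, and put $\tau=a/a'$. At every prime that is nonsplit in $E$, the number $\tau=N(\xi/\xi')$ is a norm from $K$. So the form $\tau N_K\perp-N_E$ is isotropic at every place, and hence over $\Q$. After composing $\phi$ with an endomorphism of $\mathbf A$, we may assume that $\tau=N\zeta$ with $\zeta\in E^\times$.

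Take a basis $x_S$ of $V_1$ and a nonzero $x_0\in W$. We compute $\varepsilon_{\ell'}$ using $(x_S,\xi'x_0)$, $z=1$ and $o_1$, with $c=s\,Q(\xi'x_0)$. We compute $\varepsilon_\ell$ using $(x_S,\xi x_0)$, $z=\zeta$ and $o_\zeta$. Choose global finite order characters $\theta_K,\theta_E$ as in \S4.2.

The real place contributes $1$ to $\varepsilon_\ell/\varepsilon_{\ell'}$. By Lemma \ref{transfer}, a nonsplit prime $q$ contributes $\theta_{K,q}(\xi/\xi')/\theta_{E,q}(\zeta)$. At a split prime $q$ write $\theta_{E,q}=(\theta_{1,q},\theta_{2,q})$. Then $\theta_{1,q}=\chi_K\theta_{2,q}$ and $\theta_{K,q}=\theta_{2,q}\circ N$. By Lemma \ref{fib}(4) and \eqref{hatcan}, this prime contributes
\[
\chi_K(\zeta_1)=\theta_{2,q}(\tau)/\theta_{E,q}(\zeta).
\]
By \eqref{norm}, $N(\xi/\xi')$ is $\tau/\ell$ at $\ell$, is $\tau\ell'$ at $\ell'$, and is $\tau$ elsewhere. Multiply over all places, using $\theta_E(\zeta)=1$ and $\chi_K(\ell)=\chi_K(\ell')=-1$. We find
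\[
\varepsilon_\ell/\varepsilon_{\ell'}=\theta_K(\xi/\xi')\,\frac{\theta_{2,\ell}(\ell)}{\theta_{2,\ell'}(\ell')}=\theta_K(\xi/\xi')\,\theta_E(\sigma\sigma'^{-1}).
\]

The element $\sigma\sigma'^{-1}$ fixes $KE$, so $\theta_K$ and $\theta_E$ agree on it. Moreover $\xi/\xi'=(\phi\sigma)(\phi'\sigma')^{-1}$ is $\sigma\sigma'^{-1}$ followed by a $K$-linear quasi-isogeny. By the main theorem of complex multiplication \cite[Theorem 5.4]{Sh}, $\sigma\sigma'^{-1}$ acts on $K^{\rm ab}$ as the Artin symbol of $(\xi/\xi')^{-1}$. Hence $\theta_K(\xi/\xi')=\theta_K(\sigma\sigma'^{-1})^{-1}$, and $\varepsilon_\ell=\varepsilon_{\ell'}$.
\end{proof}

\end{document}
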